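# Tracy–Widom distribution for general variance profiles beyond the mean-field regime, with applications in signal detection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tests for the number of signals in a noisy data matrix are calibrated by the Tracy–Widom law. For heterogeneous noise, this law has been established for regular mean-field variance profiles and for profiles with constant row sums. We prove it under one dimension-free condition that is defined for every irreducible profile. The fluctuation scale is given explicitly by the Dyson equation and need not be $n^{-2/3}$. In the same generality, we determine the exact threshold at which signals separate from the noise. The result covers non-periodic band matrices of width $W\gg n^{5/6}$. For a smoothly modulated band it applies as soon as $W\gg n^{5/8}(\log n)^{9/8}$, with fluctuations of order $(W^2n)^{-2/9}$.

## I. Introduction

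The number of signals in a data matrix is commonly inferred from its largest singular values. This requires knowing how the largest singular values of the noise fluctuate. In applications the noise level varies across sensors and over time, and large parts of the matrix may be unobserved. One therefore wants a limit theorem that imposes no particular structure on the variances.

### A. Problem setup and test statistic

Let $Y=R+Z$ be a $p\times n$ matrix. The signal $R$ is deterministic and has bounded rank. The noise $Z$ has independent centered entries with variance matrix $S^\circ$. Let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values of $Y$. To test for $r_0$ signals against at most $r_*$, Onatski [19] proposed the statistic
$$
\mathbb T(r_0)=\max_{r_0<i\le r_*}\frac{\sigma_i^2-\sigma_{i+1}^2}{\sigma_{i+1}^2-\sigma_{i+2}^2}. \tag{1.1}
$$
It is asymptotically pivotal if the leading noise singular values fluctuate like the largest eigenvalues of the Gaussian orthogonal ensemble (GOE).

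Ding and Yang [10] proved this when $p\asymp n$, all variances lie between $n^{-4/3+\epsilon}$ and $C/n$, and $S^\circ$ satisfies irreducibility and regularity conditions. They assumed strong signals and left the exact threshold open. Their work leads to a general question. Given an arbitrary array of variances, on what scale does the largest singular value fluctuate, and when is the limit Tracy–Widom?

### B. Tracy–Widom distribution for general variance profiles

Earlier answers are of two kinds. Resolvent methods treat mean-field profiles for which the Dyson equation has a bounded solution [2], [10]; see [8], [13] for recent extensions of sample covariance models in other directions. Moment methods reach band and sparse profiles. Sodin [20] found the threshold $W\gg N^{5/6}$ for periodic band matrices, and Liu and Zou [16], [17] gave a general mixing criterion. These moment arguments assume constant row sums and symmetric entry distributions, and [16] remarks that relaxing the row-sum condition needs additional insight.

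For arbitrary profiles, matrix concentration inequalities locate the edge only with errors far above the Tracy–Widom scale [4]. Brailovskaya and van Handel [7] describe a precise understanding of the size of the fluctuations as beyond known methods.

Our main result reads as follows. We state it for symmetric matrices, which include data matrices by linearization.

**Theorem I.1** (Informal statement of Theorem III.1). *Let $H$ be real symmetric, with independent centered sub-Gaussian entries and an irreducible variance profile $S$. Let $E_+$ be the right edge of the Dyson equation and $g$ its solution at $E_+$. Let $f$ be the Perron eigenvector of $F=(g_is_{ij}g_j)$, and put*
$$
\gamma=\frac{\|f\|_3}{\langle g,f\rangle}.
$$
*If the parameter $\delta(S)$ of Definition II.2 tends to zero, then the largest eigenvalues of $(H-E_+)/\gamma$ have the joint GOE Tracy–Widom limit. A non-critical perturbation $P$ of bounded rank creates one outlier for each eigenvalue of $(\sqrt{g_i}P_{ij}\sqrt{g_j})$ above $1$, and the subsequent eigenvalues keep the same limit.*

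The parameter $\delta(S)$ compares the individual variances, and the effective resistances of the network $F$, with $\gamma$. The theorem has the following consequences.

- For mean-field Gram matrices, the regularity condition and the lower bound on the variances in [10] are replaced by the Lindeberg-type condition $\|g\|_\infty=o(\|g\|_3)$.
- For constant row sums, we recover the real undeformed case of the main theorem of [16], without symmetry of the entry distributions.
- We obtain the Tracy–Widom law for non-periodic and modulated band matrices, which belong to neither class.

Our condition is sufficient, and we do not claim that it is necessary for every profile. It does reproduce the known thresholds for periodic band matrices and for sparse noise. We treat only the top edge and real entries, and in the setting of [10] we need more moments than that paper does.

Section II contains the assumptions and examples, Section III the main results, and Section IV the strategy of proof. Appendices A–D contain the proofs.

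## II. Model assumptions and examples

All objects depend on an index $n\to\infty$. We write $x\lesssim y$ for $x\le Cy$, and $x\asymp y$ if also $y\lesssim x$. Products and functions of vectors are taken entrywise, $D_x=\operatorname{diag}(x)$, and $\|\cdot\|$ is the Euclidean or operator norm.

Let $H$ be a real symmetric $N\times N$ matrix whose entries are centered and independent up to symmetry, with
$$
\mathbb EH_{ij}^2=s_{ij}\quad(i\ne j),\qquad \mathbb EH_{ii}^2=2s_{ii}.
$$
We assume that $S=(s_{ij})\neq0$ is irreducible. Let $P$ be a deterministic symmetric matrix. The data matrix $Y$ corresponds to $N=p+n$ and
$$
H=\begin{pmatrix}0&Z\\ Z^\top&0\end{pmatrix},\qquad
P=\begin{pmatrix}0&R\\ R^\top&0\end{pmatrix},\qquad
S=\begin{pmatrix}0&S^\circ\\ S^{\circ\top}&0\end{pmatrix}. \tag{2.1}
$$
In this case the positive eigenvalues of $H+P$ are the nonzero singular values of $Y$.

For $z>0$ define
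$$
g_i(z)=\sum_{\mathcal T}z^{-2|\mathcal T|-1}\sum_{\iota:\ \iota(\mathrm{root})=i}\ \prod_{\{x,y\}\in\mathcal T}s_{\iota(x)\iota(y)}. \tag{2.2}
$$
Here $\mathcal T$ runs over rooted plane trees, $|\mathcal T|$ is the number of edges, and $\iota$ labels the vertices by elements of $\{1,\dots,N\}$. Let $E_+$ be the infimum of the $z$ for which all these series converge. This is the usual right edge of the self-consistent density [1], [11]. In the case (2.1), $E_+^2$ is the edge $\lambda_+$ of [10]. Counting trees gives $E_+^2\le4\max_i\sum_js_{ij}$. The following standard facts are proved in Appendix B.

**Lemma II.1.** *We have $E_+>0$. For $z\ge E_+$ the vector $g(z)$ is finite and solves the Dyson equation*
$$
1/g(z)=z-Sg(z). \tag{2.3}
$$
*With $g=g(E_+)$, the matrix $F=D_gSD_g$ has spectral radius one.*

Let $f$ be the positive unit eigenvector of $F$, and put
$$
\varphi=\frac f{\|f\|_3},\qquad \gamma=\frac1{\langle g,\varphi\rangle},\qquad \mathcal E(x)=\langle x,(1-F)x\rangle .
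$$

**Definition II.2.** Let $\delta=\delta(S)$ be the smallest number such that, for all $i,j$ and all $x\in\mathbb R^N$ with $\langle g,x\rangle=0$,
$$
s_{ij}g_i\le\delta\gamma,\qquad (Fx)_i^2\le\delta\gamma g_i\,\mathcal E(x). \tag{2.4}
$$

This number is finite, and it does not change when $S$ is multiplied by a constant.

**Assumption II.3.** There is $L=L_n\ge1$ such that $L^2\delta\to0$ and
$$
\mathbb E|H_{ij}|^m\le \mathbb EH_{ij}^2\,\big(L^2m\,\mathbb EH_{ij}^2\big)^{(m-2)/2}\qquad\text{for all }i,j\text{ and all integers }m\ge3 .
$$

If the standardized entries are uniformly sub-Gaussian, this says only that $\delta\to0$. Gaussian entries satisfy the moment bound with $L=1$.

**Assumption II.4.** The rank of $P$ is bounded, and the eigenvalues of $D_g^{1/2}PD_g^{1/2}$ are bounded away from $1$. We denote by $r_+$ the number of them that exceed $1$.

In the case (2.1), $r_+$ counts the singular values of $(\sqrt{g_i}\,R_{ij}\sqrt{g_{p+j}})$ above $1$. Nothing is assumed about the norm or the singular vectors of $R$.

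**Remark II.5** (Finitely many moments). Suppose that the standardized entries have bounded $\kappa$-th moments, $\kappa>2$, and that $\delta^{\kappa/2}\,\#\{(i,j):s_{ij}>0\}\to0$. Then our results still hold.

Indeed, choose $L$ with $L^2\delta\to0$ and $L^{-\kappa}\#\{(i,j):s_{ij}>0\}\to0$. For a standardized entry $X$, let $\Omega$ be the union of $\{|X|>L\}$ and an independent event of probability $L^{-\kappa}$. Then $\mathbb P(\Omega)\asymp L^{-\kappa}$ and $\mathbb E[X^2\mid\Omega]\lesssim L^2$. On $\Omega$, replace $X$ by its conditional mean plus a random sign times its conditional standard deviation. The new variables have the same first two moments and are bounded by $CL$. The matrix is unchanged with probability tending to one.

**Remark II.6** (Estimating $\delta$). Let $1=\mu_1>\mu_2\ge\cdots$ be the eigenvalues of $F$, with orthonormal eigenvectors $f_k$. Put
$$
\mathcal R_i=\sum_{k\ge2}\frac{\mu_k^2f_k(i)^2}{1-\mu_k},\qquad \chi=\sup_{x\perp f}\frac{\langle g,x\rangle^2}{\mathcal E(x)} .
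$$
Suppose $\langle g,x\rangle=0$, and let $x'$ be the projection of $x$ onto $f^\perp$. Then $(Fx)_i=(Fx')_i-\gamma\varphi_i\langle g,x'\rangle$, so Cauchy–Schwarz gives
$$
\delta\le\max_{i,j}\frac{s_{ij}g_i}\gamma+2\max_i\frac{\mathcal R_i+\gamma^2\varphi_i^2\chi}{\gamma g_i}. \tag{2.5}
$$
Summing a geometric series shows that, for a positive integer $t_0$,
$$
1-\mu_2\gtrsim 1/t_0\quad\Longrightarrow\quad \mathcal R_i\lesssim\sum_{t=1}^{t_0}(F^{2t})_{ii}. \tag{2.6}
$$

**Example II.7** (Mean-field Gram matrices). In (2.1), let $p\asymp n$ and $s_{ij}\lesssim1/n$. Suppose that some fixed powers of $S^\circ S^{\circ\top}$ and $S^{\circ\top}S^\circ$ have all entries $\gtrsim1/n$. Appendix D shows that
$$
\gamma\asymp\|g\|_3/n,\qquad \delta\lesssim\|g\|_\infty/\|g\|_3. \tag{2.7}
$$
Some condition on $g$ is needed, since a single row with critical variance changes the limit [6].

Under the regularity condition (A4) of [10], $g$ is bounded and $\delta\lesssim n^{-1/3}$. Any $\kappa>12$ then suffices in Remark II.5. If sub-Gaussian entries are observed with probability $\mathsf p$, then $L^2\asymp1/\mathsf p$, and we need $\mathsf p\gg n^{-1/3}$. This is the point at which sparsity starts to shift the edge on the Tracy–Widom scale [15].

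**Example II.8** (Constant row sums). If $S$ is stochastic, then $g=\mathbf 1$, $E_+=2$, $F=S$, $\gamma=N^{-2/3}$ and $\chi=0$.

The mixing conditions of [16] at time $t_N$ imply $\sum_{t=1}^{2t_N}(S^t)_{ij}\lesssim t_N/N$ and $1-\mu_2\gtrsim1/t_N$. By (2.5) and (2.6), $\delta\lesssim t_NN^{-1/3}$, so the hypotheses of [16] imply Assumption II.3. For the periodic band of width $W$, the same bounds with $t_N\asymp N^2/W^2$ give $\delta\lesssim N^{5/3}/W^2$. This matches the sharp threshold of [20].

**Example II.9** (Non-periodic and modulated bands). Let $W=o(n)$ and
$$
s^\circ_{ij}=\frac{a_ia_j}{2W+1}\,\mathbf 1(|i-j|\le W),\qquad -n\le i,j\le n .
$$
We use $S^\circ$ either as the profile $S$ itself or in (2.1), and consider two cases:

- (a) $a_i=1$, and $\ell=n$;
- (b) $a_i=(1+i^2/n^2)^{-1}$, and $\ell=(W^2n)^{1/3}$.

Appendix D shows that $f$ is concentrated on about $\ell$ coordinates, and that
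$$
\gamma\asymp\ell^{-2/3},\qquad \delta\lesssim \ell^{5/3}W^{-2}\log(2n/\ell). \tag{2.8}
$$

## III. Main results

### A. Tracy–Widom distribution and the detection threshold

Write $\lambda_1(\cdot)\ge\lambda_2(\cdot)\ge\cdots$ for ordered eigenvalues. We use the following classical facts [3, Section 3.9], [22]. For the GOE, with $s_{ij}=1/N$, the variables $N^{2/3}(\lambda_j-2)$ converge jointly to the points $\mathfrak a_1>\mathfrak a_2>\cdots$ of the $\mathrm{Airy}_1$ process. This is a Pfaffian point process with a locally bounded kernel, and $\mathfrak a_1$ has the type-1 Tracy–Widom law.

**Theorem III.1.** *Under Assumptions II.3 and II.4, for every fixed $k$,*
$$
\left(\frac{\lambda_{r_++j}(H+P)-E_+}{\gamma}\right)_{1\le j\le k}\ \xrightarrow{\ d\ }\ (\mathfrak a_j)_{1\le j\le k}.
$$
*Moreover, $(\lambda_{r_++j}(H+P)-\lambda_j(H))/\gamma\to0$ in probability for every fixed $j$. If $r_+\ge1$, then $(\lambda_{r_+}(H+P)-E_+)/\gamma\to\infty$ in probability.*

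Together with (2.7) and (2.8), this gives the following.

**Corollary III.2.** *Suppose that the standardized entries are uniformly sub-Gaussian and that Assumption II.4 holds. Then the conclusions of Theorem III.1 hold:*

1. *in Example II.7, if $\|g\|_\infty=o(\|g\|_3)$;*
2. *in Example II.9(a), if $W\gg n^{5/6}$, with $\gamma\asymp n^{-2/3}$;*
3. *in Example II.9(b), if $W\gg n^{5/8}(\log n)^{9/8}$, with $\gamma\asymp(W^2n)^{-2/9}$.*

### B. Consequences for the test statistic

**Corollary III.3.** *Consider (2.1) under Assumptions II.3 and II.4, with fixed $r_+<r_*$. Then*
$$
\mathbb T(r_+)\xrightarrow{\ d\ }\max_{1\le j\le r_*-r_+}\frac{\mathfrak a_j-\mathfrak a_{j+1}}{\mathfrak a_{j+1}-\mathfrak a_{j+2}},
$$
*and $\mathbb T(r_0)\to\infty$ in probability for each $r_0<r_+$. If $t_n\to\infty$ slowly enough, then $\min\{r_0:\mathbb T(r_0)<t_n\}$ equals $r_+$ with probability tending to one.*

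*Proof.* By (B.2) below, $\gamma/E_+\to0$. Hence $(\sigma_{r_++j}^2-E_+^2)/(2E_+\gamma)$ converges jointly to $\mathfrak a_j$, which gives the first claim. For $r_0<r_+$,
$$
\mathbb T(r_0)\ge\frac{\sigma_{r_+}-\sigma_{r_++1}}{\sigma_{r_++1}-\sigma_{r_++2}}\to\infty
$$
in probability. The last claim follows from the first two. ∎

Thus the test counts exactly the signals above the threshold, and its critical values require no knowledge of $S$.

## IV. Proof strategy

Put $K=E_+/\gamma$. Following Soshnikov [21], we study traces of powers of order $K$. For $\nu\ge1$ define the signed measure
$$
\mathfrak M=\sum_{k\in\mathbb Z_{\ge0}^\nu}\mathbb E\Big[\prod_{a=1}^\nu\frac{\gamma\operatorname{tr}H^{k_a}}{E_+^{k_a+1}}\Big]\,\boldsymbol\delta_{k/K},
$$
where $\boldsymbol\delta_t$ is the unit mass at $t$. For a deterministic unit vector $\xi$, let $\hat\xi=D_g^{-1/2}\xi$. Define $\mathfrak M^\xi$ in the same way, with $\langle\hat\xi,H^{k_a}\hat\xi\rangle$ in place of $\gamma\operatorname{tr}H^{k_a}$.

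**Theorem IV.1.** *Suppose that Assumption II.3 holds, and fix $\nu$.*

1. *The total variation of $\mathfrak M$ stays bounded on compact subsets of $(0,\infty)^\nu$. On $(0,\infty)^\nu$, $\mathfrak M$ converges vaguely to a measure that depends only on $\nu$.*
2. *There are probability measures $\tau^\xi$ on $[0,\infty)$, converging weakly to $\boldsymbol\delta_0$, such that $|\mathfrak M^\xi-(\tau^\xi)^{\otimes\nu}|([0,T]^\nu)\to0$ for every $T$.*

The proof has three steps.

**Step 1.** We expand the moments over graphs, remove pendant trees and contract chains. This reduction goes back to Okounkov [18]; see also [12], [16], [20]. In our setting the trees sum to $g(z)$, and the chains sum to a Green function $\mathcal G$ of $D_{g(z)}SD_{g(z)}$. Only real $z>E_+$ occur.

**Step 2.** We bound each reduced graph along a spanning tree, as in [17]. There the tree edges are summed using the row-sum condition. Our main new ingredient is a substitute for that condition. For $z=E_++w\gamma$, we construct from the Dyson equation a positive vector $h$ such that
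$$
\mathcal Gh^2\le h,\qquad \mathcal G_{ij}\lesssim\frac{\delta+w^{-1/2}}w\,h_ih_j\qquad\text{for all }w>0 .
$$
The first inequality sums out a branch point, and the second gains a factor for each cycle. There are at most about $(C\omega)^\omega$ reduced graphs with $\omega$ cycles, so the choice $w\approx\omega$ makes the expansion summable. To count graphs with edges of high multiplicity, we borrow from Bandeira and van Handel [5] the idea of comparing with a small i.i.d. matrix.

**Step 3.** For fixed $w$, $\mathcal G$ is asymptotically a multiple of $\varphi\varphi^\top$. Each trivalent vertex then contributes $\sum_i\varphi_i^3=1$, and each starting point contributes $\gamma\langle g,\varphi\rangle=1$. This explains the formula for $\gamma$ and shows that the limit does not depend on $S$.

## Appendix A. Proof of Theorem III.1

We use Theorem IV.1 and the fact that $K\to\infty$, which is proved in (B.2).

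### A. The case $P=0$

Let $\Xi^\pm$ be the point process formed by the numbers $K\log(|\lambda_i(H)|/E_+)$ with $\pm\lambda_i(H)>0$. Put $\mathcal Z^\pm(t)=\int e^{ty}\,\Xi^\pm(dy)$. For $k\ge1$,
$$
\operatorname{tr}(H/E_+)^k=\mathcal Z^+(k/K)+(-1)^k\mathcal Z^-(k/K).
$$
Fix $t>0$. Treating $|x|\le1$ and $|x|>1$ separately, we have for large $K$
$$
|x|^{Kt}\le\frac{C}{Kt}\sum_{k\text{ even},\ Kt/2\le k\le2Kt}x^k,\qquad x\in\mathbb R. \tag{A.1}
$$
By Theorem IV.1(1), every moment of $\mathcal Z^\pm(t)$ therefore stays bounded. In particular, $\Xi^+$ is tight in the vague topology. Let $\Xi$ be a subsequential limit, with transform $\mathcal Z$.

Let $\psi$ be smooth and compactly supported in $(t_1,t_2)$, where $t_1>0$. The function $t\mapsto\psi(t)e^{ty}$ has integral and total variation $O(e^{-c|y|}(e^{t_1y}+e^{t_2y}))$. Estimating its Riemann sum and its alternating sum gives
$$
\frac1K\sum_k\psi(k/K)\operatorname{tr}(H/E_+)^k=\int\psi(t)\mathcal Z^+(t)\,dt+O\Big(\frac1K\sum_{\pm}\big(\mathcal Z^\pm(t_1)+\mathcal Z^\pm(t_2)\big)\Big).
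$$
The factor $e^{-c|y|}$ and the moment bounds let us pass to the limit in expected products of such expressions. Hence the limit of $\mathfrak M$ has the continuous density $\mathbb E\prod_a\mathcal Z(t_a)$.

The GOE satisfies Assumption II.3, with $\delta=N^{-1/3}$. By Theorem IV.1(1), the density above is therefore the same as for the $\mathrm{Airy}_1$ process. By uniqueness of Laplace transforms, $\Xi$ has the same moment measures as that process.

Hadamard's inequality, applied to the Pfaffian correlation functions, bounds the $k$-th factorial moment of the number of $\mathrm{Airy}_1$ points in a compact set by $C^kk^{k/2}$. The moment measures thus determine the law, and $\Xi$ is the $\mathrm{Airy}_1$ process.

Finally, $\mathbb E\,\Xi^+([M,\infty))\lesssim e^{-M}$, so the largest $k$ points of $\Xi^+$ converge to $(\mathfrak a_j)_{j\le k}$. Since $K\log(1+x/K)\to x$ locally uniformly, the theorem follows for $P=0$.

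### B. General $P$

**Lemma A.1.** *Fix $y\in\mathbb R$ and let $z=E_++y\gamma$. For deterministic unit vectors $\xi$, we have $\langle\hat\xi,(z-H)^{-1}\hat\xi\rangle\to1$ in probability.*

*Proof.* Let $k_0\in[K,K+2)$ be even. Then
$$
\langle\hat\xi,(z-H)^{-1}\hat\xi\rangle=\sum_{k<k_0}\frac{\langle\hat\xi,H^k\hat\xi\rangle}{z^{k+1}}+\langle\hat\xi,(H/z)^{k_0}(z-H)^{-1}\hat\xi\rangle .
$$
For $k<k_0$ we have $(E_+/z)^{k+1}=1+O((k+1)/K)$. By Theorem IV.1(2) with $\nu=1,2$, the sum tends to $1$ in $L^2$.

On the event $\operatorname{dist}(z,\operatorname{spec}H)\ge\epsilon\gamma$, inequality (A.1) bounds the remainder by
$$
\frac C\epsilon\sum_{k\text{ even},\ k_0/2\le k\le2k_0}\frac{\langle\hat\xi,H^k\hat\xi\rangle}{E_+^{k+1}} .
$$
This is nonnegative, and its expectation tends to zero by Theorem IV.1(2). By the case $P=0$, the limiting probability of the event tends to one as $\epsilon\downarrow0$. ∎

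We now use the usual finite-rank reduction, as in [14]. Write $D_g^{1/2}PD_g^{1/2}=V\Theta V^\top$, where $V$ has orthonormal columns and $\Theta$ is diagonal and invertible. Put $U=D_g^{-1/2}V$, and let $\mathrm n_+$ denote the number of positive eigenvalues. Comparing the two Schur complements of
$$
\begin{pmatrix}H-z&U\\U^\top&-\Theta^{-1}\end{pmatrix}
$$
gives, for $z\notin\operatorname{spec}H$,
$$
\mathrm n_+(H+P-z)-\mathrm n_+(H-z)=\mathrm n_+\big(U^\top(z-H)^{-1}U-\Theta^{-1}\big)-\mathrm n_+(-\Theta^{-1}).
$$
Take $z=E_++y\gamma$. By Lemma A.1 and polarization, $U^\top(z-H)^{-1}U-1\to0$ in probability. The eigenvalues of $1-\Theta^{-1}$ are bounded away from zero. With probability tending to one, the right side therefore equals
$$
\mathrm n_+(1-\Theta^{-1})-\mathrm n_+(-\Theta^{-1})=r_+.
$$
Apply this to all $y$ in a finite grid that is arbitrarily long and fine. Together with the case $P=0$, this proves all assertions of Theorem III.1. ∎

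## Appendix B. The Dyson equation near the edge

*Proof of Lemma II.1.* Decomposing a tree at the first edge of its root gives (2.3) for $z>E_+$. Thus $Sg(z)<z$ and $g(z)\ge1/z$. Every column of $S$ is nonzero, so $E_+>0$ and $g(z)$ stays bounded as $z\downarrow E_+$. Monotone convergence gives (2.3) at $E_+$.

For $z>E_+$, the positive vector $x=-g'(z)/g(z)$ satisfies $x=g(z)+D_{g(z)}SD_{g(z)}x$. So $D_{g(z)}SD_{g(z)}$ has spectral radius less than one, and that of $F$ is at most one. If it were less than one, the implicit function theorem would continue $g(z)$ analytically through $E_+$. This contradicts Pringsheim's theorem. ∎

### A. Basic estimates

Assume $\delta\le1$ and put $b=\gamma g$. We have
$$
F\varphi=\varphi,\qquad \langle b,\varphi\rangle=\sum_i\varphi_i^3=1,\qquad \|(1-F)x\|^2\le2\mathcal E(x)\le4\|x\|^2 .
$$
Apply (2.4) to $x-\langle b,x\rangle\varphi$. This gives, for every $x$,
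$$
F_{ij}\le\delta\min(b_i,b_j),\qquad |(Fx)_i-\langle b,x\rangle\varphi_i|^2\le\delta b_i\mathcal E(x). \tag{B.1}
$$
The first bound gives $\varphi_i=(F\varphi)_i\le\delta$. Since $b_i\ge1/K$, it follows that $1=\langle b,\varphi\rangle\ge K^{-1}\delta^{-2}$. Thus
$$
\|\varphi\|_\infty\le\delta,\qquad K\ge\delta^{-2}. \tag{B.2}
$$
Next, write
$$
\langle\varphi^2-b,x\rangle=\langle\varphi^2,Fx-\langle b,x\rangle\varphi\rangle+\langle\varphi^2,(1-F)x\rangle .
$$
We have $\langle\varphi^2,\sqrt b\rangle\le1$ by Cauchy–Schwarz, and $\|\varphi^2\|\le\sqrt\delta$. Therefore
$$
|\langle\varphi^2-b,x\rangle|\le3\sqrt{\delta\mathcal E(x)},\qquad \|b\|\le6\sqrt\delta, \tag{B.3}
$$
where the second bound follows from the first with $x=b$.

For $w>0$ and $z=E_++w\gamma$, define
$$
u=1-\frac{g(z)}g,\qquad v=\frac u{1-u},\qquad \rho=b(1-u)=\gamma g(z),\qquad h=\sqrt{u^2+w\rho},\qquad \beta(w)=\langle b,u\rangle .
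$$
By (2.2), $u$ and $\beta$ are increasing and concave in $w$, and vanish at $w=0$. Subtracting the equations (2.3) at $z$ and at $E_+$ gives
$$
v=wb+Fu,\qquad\text{equivalently}\qquad (1-F)u+uv=wb. \tag{B.4}
$$
Taking the inner product with $u$, we get
$$
\mathcal E(u)+\|u\|_3^3\le w\beta(w). \tag{B.5}
$$

**Lemma B.1.** *For all $w>0$, $\beta(w)\ge\frac13\min(\sqrt w,1/\delta)$. For fixed $w$ and $\delta\to0$, we have $\beta(w)\to\sqrt w$ and $\beta'(w)\to1/(2\sqrt w)$.*

*Proof.* By (B.4), $u$ minimizes the convex function
$$
J(x)=\tfrac12\mathcal E(x)+\sum_i\int_0^{x_i}\frac{t^2\,dt}{1-t}-w\langle b,x\rangle,\qquad x\in[0,1)^N .
$$
The minimum $J_*(w)$ is concave in $w$, and $J_*'=-\beta$. Testing with $x=t\varphi$ gives
$$
-w\beta(w)\le J_*(w)\le\frac{t^3}{3(1-t\delta)}-wt,\qquad 0\le t<1/\delta .
$$
The choice $t=\frac12\min(\sqrt w,1/\delta)$ proves the first claim.

By (B.3) and Hölder's inequality, $\beta\le\|u\|_3+3\sqrt{\delta\mathcal E(u)}$. Hence
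$$
J_*(w)\ge\tfrac13\|u\|_3^3-w\|u\|_3+\tfrac12\mathcal E(u)-3w\sqrt{\delta\mathcal E(u)}\ge-\tfrac23w^{3/2}-\tfrac92\delta w^2 .
$$
With $t=\sqrt w$ in the upper bound, we obtain $J_*(w)\to-\frac23w^{3/2}$. When concave functions converge to a smooth limit, so do their derivatives. Apply this first to $J_*$ and then to $\beta$. ∎

### B. Green function estimates

For $w,w'>0$, let $D$ be the diagonal matrix with entries $D_i=\sqrt{(1-u_i(w))(1-u_i(w'))}$, and put
$$
F_{w,w'}=DFD,\qquad \mathcal G_{w,w'}=\sum_{t\ge1}F_{w,w'}^t .
$$
We write $F_w$ and $\mathcal G_w$ when $w'=w$. These matrices have nonnegative entries, which decrease in $w$ and $w'$, and $\|F_{w,w'}\|<1$.

**Lemma B.2.** *For all $w>0$ we have $w\rho\le u\le h$ and $h^2\le2u\le2$. With an absolute constant $C$,*
$$
\mathcal G_wh^2\le u,\qquad \mathcal G_w(i,j)\le C\,\frac{\delta+w^{-1/2}}w\,h_ih_j, \tag{B.6}
$$
$$
F_w(i,j)\le\frac\delta wh_ih_j,\qquad \sum_jF_w(i,j)^2\le C\frac\delta wh_i^2. \tag{B.7}
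$$

*Proof.* By (B.4), $F_wv=(1-u)Fu=u-w\rho$. This vector is nonnegative, which gives the first assertions. Also $(1-F_w)v=uv+w\rho\ge h^2$. Applying $\mathcal G_w$ gives $\mathcal G_wh^2\le F_wv\le u$.

For general $w,w'$, let $A=D^{-2}-F$. It is positive definite, $A\ge1-F$, and
$$
\mathcal G_{w,w'}=D(F+FA^{-1}F)D=DFA^{-1}D^{-1}. \tag{B.8}
$$
Put $q=A^{-1}b$ and $B=\langle b,q\rangle$, so that $\mathcal E(q)\le B$. By (B.4), $A(u(w)-u(w'))=(w-w')b$. Thus $B=(\beta(w)-\beta(w'))/(w-w')$, and $B=\beta'(w)$ when $w=w'$.

The $A$-orthogonal complement of $q$ is $b^\perp$. Hence $F(A^{-1}-qq^\top/B)F$ is positive semidefinite, and its $i$-th diagonal entry is
$$
\sup_{x\perp b}\frac{(Fx)_i^2}{\langle x,Ax\rangle}\le\delta b_i .
$$
Together with (B.1), this yields
$$
\Big|\frac{\mathcal G_{w,w'}(i,j)}{D_iD_j}-\frac{(Fq)_i(Fq)_j}B\Big|\le2\delta\sqrt{b_ib_j},\qquad |(Fq)_i-B\varphi_i|^2\le\delta b_iB. \tag{B.9}
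$$

Now take $w'=w$, so that $D_i=1-u_i$ and $D_i^2b_i\le\rho_i\le h_i^2/w$. By (B.1), (B.4) and (B.5),
$$
|v_i-wb_i-\beta\varphi_i|\le\sqrt{\delta b_iw\beta}. \tag{B.10}
$$
In particular $\beta\varphi_i\le v_i+\sqrt{\delta b_iw\beta}$, and so
$$
D_i^2\varphi_i^2\le2\big(\beta^{-2}+\delta\beta^{-1}\big)h_i^2. \tag{B.11}
$$
Concavity gives $B\le\beta/w$. Therefore
$$
\frac{D_i^2(Fq)_i^2}B\le2BD_i^2\varphi_i^2+2\delta D_i^2b_i\le\frac{4\beta^{-1}+6\delta}w\,h_i^2 .
$$
With (B.9) and Lemma B.1, this proves (B.6).

The first bound in (B.7) follows from (B.1). For the second, apply (B.1) to $Dx$ with $\|x\|=1$, and then use (B.11):
$$
\sum_jF_w(i,j)^2=D_i^2\sup_{\|x\|=1}(FDx)_i^2\le2D_i^2\varphi_i^2\|\rho\|^2+4\delta D_i^2b_i\le4\Big(\frac{\|\rho\|^2}{\beta^2}+\frac{\delta\|\rho\|^2}\beta+\frac\delta w\Big)h_i^2 .
$$
Since $\rho\le\min(b,u/w)$, we have $\|\rho\|^2\le\min(36\delta,\beta/w)$. So the middle term is at most $\delta/w$. The first term is $O(\delta/w)$ by Lemma B.1: use $\|\rho\|^2\le36\delta$ if $w\le\delta^{-2}$, and $\|\rho\|^2\le\beta/w$ otherwise. ∎

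Put $\hat h=\varphi+\sqrt b$. In the next lemma, all bounds on vectors and matrices are entrywise and uniform in the indices.

**Lemma B.3.** *Fix $w,w'>0$, and put $c=(\sqrt w+\sqrt{w'})^{-1}$ and $\mathcal G=\mathcal G_{w,w'}$. As $\delta\to0$,*
$$
\|\hat h\|_\infty\to0,\qquad h\asymp\hat h,\qquad \langle u,\hat h^2\rangle\lesssim1,\qquad \langle\hat h,\varphi^2\rangle\le2,\qquad \langle b,\hat h^2\rangle\to0,
$$
$$
\mathcal G\hat h^2\lesssim u(\min(w,w'))\lesssim\hat h,\qquad \mathcal G(i,j)=c\varphi_i\varphi_j+o(\hat h_i\hat h_j),
$$
$$
\mathcal G\varphi^2=c\varphi+o(\hat h),\qquad \mathcal Gb=c\varphi+o(\hat h).
$$

*Proof.* By (B.2), (B.3), (B.10) and Lemma B.1, we have $\|\hat h\|_\infty\to0$ and $u=\sqrt w\,\varphi+o(\hat h)$. Hence $h\asymp\hat h$. The rest of the first line follows from (B.2), (B.3) and (B.5). The bound on $\mathcal G\hat h^2$ follows from (B.6) and monotonicity.

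Since $B\to c$ and $D_i\to1$ uniformly, (B.9) gives the asymptotics of $\mathcal G(i,j)$. Summing against $\varphi_j^2$ gives those of $\mathcal G\varphi^2$. Finally, $\mathcal GDb=DFq=c\varphi+o(\hat h)$ by (B.8) and (B.9), while $b-Db=o(\hat h^2)$. ∎

## Appendix C. Proof of Theorem IV.1

We call $\mathfrak M$ the *closed* case and $\mathfrak M^\xi$ the *open* case. Constants may depend on $\nu$, and we assume $L^2\delta\le1$.

### A. Expansion over shapes

Given $k\in\mathbb Z_{\ge0}^\nu$, walk $a$ has *positions* $(a,0),\dots,(a,k_a)$. Consecutive positions are joined by *steps*. Write $|k|=\sum_ak_a$.

A *shape* of length $k$ is a partition of the steps into blocks of size at least two, together with an orientation of every step. Reversing all steps of a block does not change the shape. Within each block, we identify all tails and we identify all heads. In the closed case we also identify $(a,0)$ with $(a,k_a)$. No other identifications are made.

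The result is a multigraph whose vertices are classes of positions and whose edges are the blocks. The size of a block $e$ is its *multiplicity* $m_e$. An edge is *heavy* if $m_e\ge3$, and a shape without heavy edges is a *pairing*. A vertex is *marked* if it contains an end position of a walk. Let $d(x)$ be half the sum of the multiplicities of the half-edges at $x$. An unmarked vertex $x$ consists of exactly $d(x)$ positions.

Expand the moment in the definition of $\mathfrak M$ or $\mathfrak M^\xi$ in matrix entries, and group the steps that use the same entry. We obtain a sum over shapes, and over those labelings of the vertices by $\{1,\dots,N\}$ in which distinct edges receive distinct unordered pairs. An edge of multiplicity $m$ with labels $i,j$ has weight $\mathbb EH_{ij}^m$ if $i\ne j$. If $i=j$, its weight is $2^{1-m}\mathbb EH_{ii}^m$, because all $2^{m-1}$ orientations then occur. In both cases the weight equals $s_{ij}$ for $m=2$, and its modulus is at most
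$$
\alpha_m(i,j)=s_{ij}(L^2ms_{ij})^{(m-2)/2}.
$$
Shapes with parallel edges have no such labeling. Here two loops at one vertex count as parallel.

For the Gaussian matrix with the same profile, the pairings contribute exactly the same amount to this expansion. On the other hand, Wick's formula expresses the Gaussian moment as the sum over pairings with *unrestricted* labels. We conclude:

> $(*)$ The moment of $H$ equals the sum over pairings with unrestricted labels, up to an error. The error is at most twice the sum over non-pairings without parallel edges, taken with unrestricted labels, weights $\alpha_m$, and $|\hat\xi|$ in place of $\hat\xi$.

### B. Reduction to schemes

We simplify a shape by two operations.

First, an unmarked vertex with $d=1$ is a single position between two steps that form a block. Delete this position and the two steps, and merge the neighbouring positions. Repeat as long as possible. The deleted edges form pendant trees, each traversed in contour order. The original shape is recovered uniquely by inserting a rooted plane tree at every remaining position, including the end positions.

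Second, consider an unmarked vertex with exactly two half-edges, both of multiplicity two. Each of its two positions has a step in each half-edge, since otherwise the positions would not have been identified. The half-edges belong to different edges, since every component contains a marked vertex. Merge these two edges, and repeat as long as possible. The inverse operation replaces each edge of multiplicity two by a chain of arbitrary length $t\ge1$.

We call the result a *scheme*. In a scheme, every unmarked vertex either has $d\ge3$ or is a *4-leaf*, meaning that it has a single half-edge, of multiplicity four. A scheme is *admissible* if no two heavy edges are parallel. Every shape occurring in $(*)$ reduces to an admissible scheme. A scheme is *proper* if all its walks have positive length.

For a scheme $\sigma$, define a positive measure $\mathfrak m_\sigma$ as follows. Each shape of length $k$ that reduces to $\sigma$, with each unrestricted labeling, contributes at the point $k/K$ the mass
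$$
\prod_aE_+^{-k_a-1}\prod_e\alpha_{m_e}.
$$
This is multiplied by $\gamma$ for each closed walk, and by $|\hat\xi_i\hat\xi_j|$ for each open walk with end labels $i,j$.

Let $\tau$ and $\tau^\xi$ be the measures of the scheme consisting of one walk of length zero, in the closed and open case respectively. Every $\mathfrak m_\sigma$ is a product of copies of these and at most one measure of a proper scheme.

Define the *amplitude*
$$
\mathcal A_\sigma(w_1,\dots,w_\nu)=\int\prod_a(1+w_a/K)^{-Kt_a-1}\,\mathfrak m_\sigma(dt).
$$
This replaces $E_+^{-k_a-1}$ by $z_a^{-k_a-1}$, where $z_a=E_++w_a\gamma$. By (2.2), the trees inserted at a position of walk $a$ with label $i$ sum to $g_i(z_a)$. Assign $\sqrt{g_i(z_a)}$ to each side of the position, and sum over the chain lengths. For proper $\sigma$, the amplitude becomes the sum, over all labelings of $\sigma$, of the product of the following factors:

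- $\mathcal G_{w_a,w_{a'}}(i,j)$ for an edge of multiplicity two used by walks $a$ and $a'$;
- $m^{(m-2)/2}F_w(i,j)\,(L^2F_w(i,j))^{(m-2)/2}$ for a heavy edge of multiplicity $m$, when all $w_a$ equal $w$, which is the only case needed;
- $\rho_i(w_a)$ at the starting vertex of each closed walk;
- $|\hat\xi_i|\sqrt{g_i(z_a)}\le|\xi_i|$ at each end of an open walk.

### C. Counting schemes

For a proper scheme of length $k$, with vertex set $V$, edge set $E$ and $c_\sigma$ components, define
$$
\omega=(|E|-|V|+c_\sigma)+\sum_e\Big(\frac{m_e}2-1\Big)=\frac{|k|}2-|V|+c_\sigma,\qquad \varkappa(\sigma)=\prod_em_e^{(m_e-2)/2}.
$$
We call $\omega\in\frac12\mathbb Z_{\ge0}$ the *order* of $\sigma$.

**Lemma C.1.** *A proper scheme of order $\omega$ has $|k|\le10(\omega+\nu)$. The sum of $\varkappa(\sigma)$ over admissible proper schemes of order $\omega$ is at most $C^{\omega+1}(\omega+1)^\omega$.*

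*Proof.* There are at most $2\nu$ marked vertices, each with $d\ge1$, and at most $2\omega$ 4-leaves. Since $\sum_x(d(x)-2)=|k|-2|V|\le2\omega$, there are at most $2\omega+2\nu$ other vertices. So $|V|\le4(\omega+\nu)$ and $|k|\le10(\omega+\nu)$.

Replace every edge of multiplicity two by a chain of length three. This maps admissible schemes injectively to shapes without parallel edges, and it preserves $\omega$ and $\varkappa$. The new length $k'$ and vertex set $V'$ satisfy
$$
|k'|/2-\omega\le|V'|\le|k'|\le30(\omega+\nu).
$$

Let $M=60(\omega+\nu)$. Let $X$ be a symmetric $M\times M$ matrix whose entries on and above the diagonal are independent copies of $C_0|G|\epsilon$. Here $G$ is standard Gaussian, and $\epsilon$ is independent of $G$ and equals $2$ or $-1$ with probabilities $\frac13$ and $\frac23$. The entries are centered and sub-Gaussian. For a large constant $C_0$, their $m$-th moment is at least $m^{m/2}$ for every $m\ge2$.

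The standard bound $\mathbb P(\|X\|>C(\sqrt M+t))\le4e^{-t^2}$ [23, Corollary 4.4.8] gives
$$
\mathbb E\prod_a\langle\mathbf 1,X^{k'_a}\mathbf 1\rangle\le M^\nu\,\mathbb E\|X\|^{|k'|}\le M^\nu(C\sqrt M)^{|k'|}.
$$
All terms in the expansion of the left side are nonnegative. Each of our shapes has at least $(M/2)^{|V'|}$ injective labelings, and each such labeling gives a term of size at least $\varkappa(\sigma)$. A term determines the shape up to the orientations of its steps, so it is counted at most $2^{|k'|}$ times.

For fixed $k'$, the sum of $\varkappa(\sigma)$ is therefore at most $C^{|k'|}M^{\omega+\nu}$. Summing over $k'$ finishes the proof. ∎

### D. Bounds and limits of amplitudes

**Lemma C.2.** *For every proper scheme $\sigma$ of order $\omega$ and every $w\ge1$,*
$$
\mathcal A_\sigma(w,\dots,w)\le C^{\omega+1}\varkappa(\sigma)\,w^\nu\Big(\frac{L^2\delta+w^{-1/2}}w\Big)^\omega .
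$$
*For fixed proper $\sigma$, we have $\mathcal A_\sigma(1,\dots,1)\to0$ unless $\sigma$ is a closed pairing.*

*Proof.* Let $\vartheta=C(L^2\delta+w^{-1/2})/w$, and set aside the factor $\varkappa(\sigma)$. First sum over the label of each 4-leaf, and delete it with its edge. By (B.7), this leaves at most $\vartheta h^2$ at its neighbour. In every remaining heavy edge use
$$
(L^2F_w(i,j))^{(m-2)/2}\le(\vartheta h_ih_j)^{(m-2)/2}.
$$
We have now collected $\vartheta$ to the power $\sum_e(m_e/2-1)$. Each remaining edge carries $\mathcal G_w$, or $F_w\le\mathcal G_w$ if it is heavy.

*Closed case.* In each component choose a spanning tree rooted at a marked vertex $o$. Bound each non-tree edge by $\vartheta h_ih_j$, using (B.6). The total power of $\vartheta$ is then $\omega$.

Sum over the labels from the leaves towards $o$. We claim that summing out a vertex $x\ne o$ passes at most $u$ to its parent, at the cost of a factor $C^{d(x)}$. Suppose this holds for the children of $x$. Since $u\le h$, the vertex $x$ carries at most $h^{d(x)-1}$, and an additional factor $\rho\le h^2$ if it is marked. The exponent of $h$ is at least two in either case. As $h\le\sqrt2$, the inequality $\mathcal G_wh^2\le u$ proves the claim.

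If $d(o)=1$, then $o$ carries at most $\rho u$. Otherwise it carries at most $C^{d(o)}\rho h^2\le2C^{d(o)}\rho u$. By concavity and Lemma B.1,
$$
\langle\rho,u\rangle\le\beta(w)\le w\beta(1)\lesssim w.
$$
There are at most $\nu$ components, and $\sum_xd(x)=|k|\le10(\omega+\nu)$. This proves the bound.

*Open case.* Consider the subgraph formed by the edges of odd multiplicity. Its vertices of odd degree are exactly those containing an odd number of end positions. Deleting cycles leaves a forest with the same odd vertices. This forest splits into edge-disjoint paths that join them in pairs. Adding paths of length zero, we obtain $\nu$ paths that pair off the $2\nu$ end positions. All their edges are heavy.

Extend the union of these paths to a spanning forest in which each tree contains exactly one component of the union. Bound the non-forest edges by $\vartheta h_ih_j$. The total power of $\vartheta$ is between $\omega$ and $\omega+\nu$, and $\vartheta\lesssim1$.

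The vertices off the paths are unmarked, and we sum them out as before. On the paths, use $h\le\sqrt2$. The remaining sum only increases if different paths are labeled independently. It is therefore at most a product of terms $\langle|\xi|,F_w^j|\xi|\rangle\le1$. This proves the bound.

For the last assertion take $w=1$. If $\sigma$ has a heavy edge, then by (B.7) the first paragraph holds with $CL^2\delta$ in place of $\vartheta$. This gives a factor $O(L\sqrt\delta)$. If $\sigma$ is an open pairing, the paths are single vertices with $d\ge1$. This leaves a factor $\|h\|_\infty\to0$. ∎

**Lemma C.3.** *Let $\sigma$ be a fixed proper closed scheme that is a pairing, and fix $w_a\ge1$. For an edge $e$ used by walks $a$ and $a'$, put $c_e=(\sqrt{w_a}+\sqrt{w_{a'}})^{-1}$. If every marked vertex has degree one and every other vertex has degree three, then $\mathcal A_\sigma\to\prod_ec_e$. Otherwise $\mathcal A_\sigma\to0$.*

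*Proof.* We may assume that $\sigma$ is connected. Choose a spanning tree rooted at a marked vertex $o$. Replace the kernel of each non-tree edge by $c_e\varphi_i\varphi_j$. By Lemma B.3, and the summation in Lemma C.2 at $w=\min_aw_a$, this changes the amplitude by $o(1)$.

Now sum from the leaves towards $o$. By induction, each vertex $x\ne o$ passes to its parent a constant multiple of $\varphi$ plus $o(\hat h)$. Indeed, the product $Y_x$ of the factors at $x$, other than the edge to its parent, is

- a constant multiple of $\varphi^2$ plus $o(\hat h^2)$, if $x$ is unmarked and has degree three;
- $b+o(\hat h^2)$, if $x$ is marked and has degree one;
- $O(\hat h^3)=o(\hat h^2)$ otherwise.

By Lemma B.3, the parent edge $e$ maps both $\varphi^2$ and $b$ to $c_e\varphi+o(\hat h)$, and it maps $o(\hat h^2)$ to $o(\hat h)$.

If $o$ has degree at least two, the final sum is $O(\langle b,\hat h^2\rangle)=o(1)$. Suppose that $o$ has degree one, with edge $e$ and child $x$. Then $x$ is not a marked vertex of degree one, since a component with a single such edge carries only one closed walk. So $Y_x=c'\varphi^2+o(\hat h^2)$ for a constant $c'$, and the final sum is $\langle\mathcal G\rho,Y_x\rangle$.

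We have both $\mathcal G\rho\lesssim u$ and $\mathcal G\rho=c_e\varphi+o(\hat h)$. Since $\langle u,\hat h^2\rangle$ and $\langle\hat h,\varphi^2\rangle$ are bounded, the sum tends to $c_ec'\sum_i\varphi_i^3=c_ec'$. Collecting the constants gives the stated limit. ∎

### E. Conclusion of the proof

Since $K\to\infty$, for fixed $w,\epsilon>0$ and large $n$ we have
$$
(1-\epsilon)e^{-wt}\le(1+w/K)^{-Kt-1}\le e^{-(w-\epsilon)t}\qquad\text{for all }t\ge0.
$$
So the continuity theorem for Laplace transforms applies to amplitudes.

The amplitude of $\tau$ is $\sum_ib_i-\beta(w)$. Differentiating and using Lemma B.1 gives
$$
\int(t+1/K)(1+w/K)^{-Kt-2}\,\tau(dt)\to\frac1{2\sqrt w}.
$$
Hence $\tau\to(2\sqrt\pi)^{-1}t^{-3/2}dt$ vaguely on $(0,\infty)$. The measure $\tau^\xi$ has total mass one, and its amplitude is $\sum_i\xi_i^2(1-u_i)\to1$. Hence $\tau^\xi\to\boldsymbol\delta_0$.

For a proper scheme, $\mathfrak m_\sigma([0,T]^\nu)\le e^{\nu(T+1)w}\mathcal A_\sigma(w,\dots,w)$. Choose $w=\omega+1$. Lemmas C.1 and C.2 give
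$$
\sum_{\substack{\sigma\text{ proper, admissible}\\ \text{of order }\omega}}\mathfrak m_\sigma([0,T]^\nu)\le C_T^{\omega+1}\big(L^2\delta+(\omega+1)^{-1/2}\big)^\omega .
$$
Because $L^2\delta\to0$, this is summable in $\omega$, uniformly for large $n$. There are finitely many schemes of each order, so we may take limits in $(*)$ scheme by scheme.

In the closed case, the schemes with a heavy edge contribute $o(1)$ by Lemma C.2. The pairings have limits independent of the model, by Lemma C.3 and the limit of $\tau$. This proves (1). In the open case, every scheme with a walk of positive length contributes $o(1)$, and the remaining scheme gives $(\tau^\xi)^{\otimes\nu}$. This proves (2). ∎

## Appendix D. Verification of the examples

### A. Proof of (2.7)

We have $E_+\lesssim1$, and hence $g\gtrsim1$. For some fixed $t$, $(F^{2t})_{ij}\gtrsim g_ig_j/n$ for all row indices $i,j$. The same holds for column indices. Since $\|F\|=1$, it follows that $\|g\|^2\asymp n$.

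From $f=Ff$ we get $f\lesssim g/\sqrt n$. The row part and the column part of $f$ each have squared norm $1/2$, so each has inner product $\gtrsim\sqrt n$ with $g$. Then $f=F^{2t}f$ gives $f\gtrsim g/\sqrt n$. Therefore $\gamma\asymp\|g\|_3/n$ and $\varphi\asymp g/\|g\|_3$.

On the row indices, the matrix $(F^{2t})_{ij}-cf_if_j$ is entrywise nonnegative for a small constant $c$. Its Perron eigenvalue is $1-c/2$. Hence $1-\mu_2\gtrsim1$, which gives $\mathcal R_i\lesssim(F^2)_{ii}\lesssim g_i^2/n$ and $\chi\lesssim n$. Now (2.5) gives (2.7).

Condition (A4) of [10] requires
$$
\frac1p\sum_l\frac1{\epsilon+n\|S^\circ_i-S^\circ_l\|^2}\ge\Gamma(\epsilon)
$$
for every row $S^\circ_i$, and likewise for columns, where $\Gamma(\epsilon)\to\infty$ as $\epsilon\downarrow0$. By (2.3), $|g_i^{-1}-g_l^{-1}|\lesssim\sqrt n\|S_i^\circ-S_l^\circ\|$. As in [1], this gives $\Gamma(g_i^{-2})\lesssim\|g\|^2/n\lesssim1$ whenever $g_i\ge1$. So $g$ is bounded under (A4). ∎

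### B. Proof of (2.8)

We first take $S=S^\circ$. Let $I=\{-n,\dots,n\}$, and let $\mathsf K$ be the operator on $\mathbb Z$ that averages over $[i-W,i+W]$. Its Fourier symbol satisfies
$$
1-\hat{\mathsf K}(\theta)\gtrsim\min(1,W^2\theta^2),\qquad |\hat{\mathsf K}(\theta)|\lesssim\frac1{1+W|\theta|},\qquad \hat{\mathsf K}\ge-\tfrac12 .
$$
In particular, $(\mathsf K^{2t})_{ii}\lesssim1/(W\sqrt t)$.

Put $\varepsilon=W^2/\ell^2$, which tends to zero. In case (b), $\varepsilon=\ell/n$. Let $y=ag$ on $I$ and $y=0$ elsewhere, and put
$$
\eta=y-1,\qquad \Delta=2-E_+\ge0,\qquad U=E_+(1/a-1).
$$
Then $F=D_y\mathsf KD_y$, and $y\ge1/4$ on $I$. On $I$, equation (2.3) takes the equivalent forms
$$
1/y+\mathsf Ky=E_++U,\qquad (1-\mathsf K)\eta=\eta^2/y+\Delta-U. \tag{D.1}
$$
Both $y$ and $f$ are even and nonincreasing in $|i|$. Indeed, $\mathsf K$ preserves this property, $y$ is the limit of the iteration $y\mapsto\mathbf 1_I/(E_+/a-\mathsf Ky)$ started at zero, and $f$ is proportional to $\lim_tF^t\mathbf 1$.

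**Step 1: $\Delta\lesssim\varepsilon^2$.** Let $\psi_i=(1-4i^2/\ell^2)_+^4$. Testing the first equation in (D.1) against $\psi$ gives
$$
\sum\psi(E_++U)=\sum(\psi/y+y\mathsf K\psi)\ge2\sum\sqrt{\psi\,\mathsf K\psi}=2\sum\psi-\sum\big(\sqrt\psi-\sqrt{\mathsf K\psi}\big)^2 .
$$
Taylor's formula gives $|\mathsf K\psi-\psi|\lesssim\varepsilon(\sqrt\psi+\varepsilon)$. So each term of the last sum is $O(\varepsilon^2)$, and there are $O(\ell)$ nonzero terms. Since $\sum\psi\asymp\ell$ and $U\lesssim\varepsilon^2$ on the support of $\psi$, the claim follows.

**Step 2: $y\le1+C\varepsilon$.** Let $\mathcal D=\langle\eta_+,(1-\mathsf K)\eta_+\rangle$. Using $\mathcal E(\eta_+/y)\ge0$ and then (D.1), we get
$$
\sum\eta_+^3\frac{y+1}{y^2}\le\mathcal D\le\langle\eta_+,(1-\mathsf K)\eta\rangle\le\sum\frac{\eta_+^3}y+\Delta\sum_{I_1}\eta_+ . \tag{D.2}
$$
Here $I_1=I\cap[-C_1\ell,C_1\ell]$, with $C_1\ge1$ so large that $U\ge\Delta$ on $I\setminus I_1$. Thus $\sum\eta_+^3/y^2\le\Delta\sum_{I_1}\eta_+$.

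Since $\mathsf Ky\le4$ on $I$, we have $\sum_{I_1}y\lesssim\ell$. Hölder's inequality then yields
$$
\sum_{I_1}\eta_+\le\sqrt\Delta\sum_{I_1}y\lesssim\ell\varepsilon .
$$
By (D.1),
$$
1-1/y_0\le(\mathsf K\eta_+)_0+\Delta. \tag{D.3}
$$
The right side is $O(\ell\varepsilon/W)=O(\sqrt\varepsilon)$, so $y\le2$. Then (D.2) gives $\mathcal D\lesssim\ell\varepsilon^3$. For $|j|\le\ell/2$, Cauchy–Schwarz in Fourier space gives
$$
|(\mathsf K\eta_+)_0-(\mathsf K\eta_+)_j|^2\lesssim\mathcal D\int_{-\pi}^{\pi}\frac{\hat{\mathsf K}(\theta)^2\,|1-e^{\mathrm ij\theta}|^2}{1-\hat{\mathsf K}(\theta)}\,d\theta\lesssim\frac{\ell\,\mathcal D}{W^2}\lesssim\varepsilon^2 .
$$
The average of $(\mathsf K\eta_+)_j$ over these $j$ is $O(\varepsilon)$. So $(\mathsf K\eta_+)_0\lesssim\varepsilon$, and (D.3) proves the claim.

It follows that
$$
(F^{2t})_{ii}\lesssim\frac1{W\sqrt t}\quad(1\le t\le\lceil1/\varepsilon\rceil),\qquad\text{and hence}\qquad \|f\|_\infty^2\lesssim\frac1\ell. \tag{D.4}
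$$

**Step 3: confinement.** We show that
$$
f_i\lesssim\ell^{-1/2}e^{-|i|/\ell},\qquad \sum_i\Big(1+\frac{|i|}\ell\Big)x_i^2\lesssim\frac{\mathcal E(x)}\varepsilon+\|x\|^2. \tag{D.5}
$$
In case (a) this is immediate, because $\ell=n$.

In case (b), let $C_2\ell\le j\le n$, with $C_2$ large, and put $Q=\max_{0\le i\le j}|\eta_i|$. Test the second equation in (D.1) against a smooth bump of height one supported in $[j/2,3j/4]$. The operator $1-\mathsf K$ maps this bump to a function of size $O(W^2/j^2)=O(\varepsilon)$. We obtain $j^2/n^2\lesssim Q^2+\varepsilon Q$, and so $Q\gtrsim j/n$.

By Step 2 and monotonicity, this means that $1-y_j\gtrsim j/n=\varepsilon j/\ell$. The second bound in (D.5) now follows from $\mathcal E(x)\ge\sum(1-y^2)x^2$ and Step 2.

For the first bound, note that $yf=y^2\mathsf K(yf)$, and that $y_i^2\le1-\varepsilon$ for $|i|\ge C_2\ell$ once $C_2$ is large. Since $(1-\varepsilon)\cosh(W/\ell)<1$, the maximum of $y_if_ie^{|i|/\ell}$ is attained in $|i|<C_2\ell$. Now use (D.4).

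From (D.5) and $\|f\|=1$ we get $\|f\|_1\asymp\ell^{1/2}$ and $\|f\|_3\asymp\ell^{-1/6}$. Since $g\asymp1$, this gives $\gamma\asymp\ell^{-2/3}$ and $\|\varphi\|_\infty\lesssim\ell^{-1/3}$.

**Step 4: $1-\mu_2\gtrsim\varepsilon$.** We use canonical paths [9]. Let $x\perp f$ be a unit vector, and put $\zeta=x/f$. We may assume that $\mathcal E(x)\le\varepsilon$. By (D.5), for a large constant $C_3$, both $x$ and $f$ have squared mass at most $1/10$ outside $I_3=I\cap[-C_3\ell,C_3\ell]$. Hence
$$
1\le\sum_{i,j\in I_3}(x_if_j-x_jf_i)^2\lesssim\frac1\ell\sum_{i,j\in I_3}\min(f_i,f_j)^2(\zeta_i-\zeta_j)^2 .
$$
Cut $I_3$ into intervals with lengths between $W/4$ and $W/2$. Join $i$ to $j$ through one independent uniform point in each interval strictly between them. Such a path has $O(\ell/W)$ steps, each of length at most $W$, and $f\ge\min(f_i,f_j)$ along it. Summed over $i$ and $j$, the expected number of uses of any given step is $O(\ell^2/W^2)$.

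Since $2\mathcal E(x)=\sum_{k,l}F_{kl}f_kf_l(\zeta_k-\zeta_l)^2$, Cauchy–Schwarz along the paths gives
$$
1\lesssim\frac1\ell\cdot\frac\ell W\cdot\frac{\ell^2}{W^2}\sum_{|k-l|\le W}f_kf_l(\zeta_k-\zeta_l)^2\lesssim\frac{\mathcal E(x)}\varepsilon .
$$

**Step 5: conclusion.** By (2.6), (D.4) and Step 4, $\mathcal R_i\lesssim\ell/W^2$. By (D.5), Step 4 and Cauchy–Schwarz,
$$
\chi\lesssim\frac1\varepsilon\sum_{i\in I}\frac1{1+|i|/\ell}\lesssim\frac{\ell^3}{W^2}\log\frac{2n}\ell .
$$
Inserting these bounds in (2.5) gives (2.8).

In the case (2.1), $g$ consists of two copies of the vector studied above, and so does $f$ up to normalization. The eigenvalues of $F$ become $\pm\mu_k$. Since $\hat{\mathsf K}\ge-\frac12$, Step 2 gives $\mu_k\ge-\frac23$, so the gap is still $\gtrsim\varepsilon$. The bounds (D.4) and (D.5) are unchanged, and Step 5 applies as before. ∎
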